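\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Hh}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathsf a}
\newcommand{\sn}{\mathsf n}
\newcommand{\sv}{\mathsf v}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Tcal}{\mathcal T}
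\newcommand{\Ycal}{\mathcal Y}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[Rational points on horocycles in noncongruence covers]{Rational points on closed horocycles in noncongruence covers and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be any subgroup of finite index in $\SL_2(\Z)$. We prove that the points $a/q+iy$ with $(a,q)=1$ equidistribute on $\Gamma\backslash\SL_2(\R)$ as $y\to0$, provided that $y\ge q^{-2+\eps}$. The denominator runs over the integers not divisible by one auxiliary prime. It is unrestricted when the noncongruence part of the monodromy group is perfect. The exponent $2$ is optimal. For noncongruence groups the classical bounds for Fourier coefficients do not lead beyond the exponent $5/4$. The proof amplifies by the multiplications $a\mapsto ta$ and rests on spectral gaps for products of many Hecke translates of a finite cover. We also obtain a spectral gap for the Hecke correspondences of $\Gamma$ that is uniform over squarefree degrees, and the equidistribution among the cosets of $\Gamma$ of the Farey neighbours of the fractions with a given denominator.
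\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{Previous results in the literature}
Let $\Gamma$ have finite index in $\SL_2(\Z)$, let $\mu$ be the invariant probability measure on $\Gamma\backslash\SL_2(\R)$, and write
\[
\sn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
\sv(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad
\sa(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
\]
If $w\ge1$ and $\sn(w)\in\Gamma$, the reduced fractions with denominator $q$ define a probability measure on the closed horocycle of height $y$,
\begin{equation}\label{eq:mu}
\mu_{q,y}(\phi):=\frac1{w\varphi(q)}\sum_{\substack{0\le a<wq\\(a,q)=1}}\phi\big(\sn(a/q)\sa(y)\big),
\end{equation}
which does not depend on $w$. The horocycle itself equidistributes as $y\to0$, by a theorem of Sarnak \cite{Sa}. The problem is to decide how small $y$ can be, in terms of $q$, for the sample \eqref{eq:mu} to equidistribute as well. For $y=q^{-\alpha}$ with $\alpha>1$, consecutive points are a power of $q$ apart along the horocycle.

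For $\Gamma=\SL_2(\Z)$ the answer is $0<\alpha<2$, by work of Luethi \cite{Lu} and of Einsiedler, Luethi and Shah \cite{ELS}. We refer to Burrin, Shapira and Yu \cite[Section~1.1]{BSY} for the history. The range $1<\alpha<2$ is reduced to $0<\alpha<1$ by the identity
\begin{equation}\label{eq:flip}
\sn(a/q)\sa(y)=\begin{pmatrix}a&b\\q&d\end{pmatrix}\sn(-d/q)\,\sa\Big(\frac1{q^2y}\Big)\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad ad-bq=1,
\end{equation}
which also shows that equidistribution fails, for every $\Gamma$, if $q^2y$ is bounded.

If $\Gamma$ is not a congruence subgroup, then \eqref{eq:flip} does not help, since the coset of the first matrix on the right is not determined by congruences. The spectral method, developed for general lattices by Marklof and Str\"ombergsson \cite{MS}, converts a bound $n^{\vartheta}$ for normalized Fourier coefficients into the range $\alpha<2/(1+2\vartheta)$. The exponent $\vartheta=1/3$ of Good \cite{Go} and of Bernstein and Reznikov \cite{BR}, see also \cite{FFT}, corresponds to $\alpha<6/5$. The exponent $\vartheta=3/10$ of Rankin and Selberg for holomorphic cusp forms \cite{Sel} corresponds to $\alpha<5/4$. The full range would follow from the analogue of the Ramanujan conjecture for noncongruence subgroups, which is not known.

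\subsection{New results}
Let $\Gamma^\circ$ be the largest normal subgroup of $\SL_2(\Z)$ contained in $\Gamma$. The image of the principal congruence subgroup $\Gamma(M)$ in $\SL_2(\Z)/\Gamma^\circ$ is the same group $G$ for all sufficiently divisible $M$. It is trivial exactly when $\Gamma$ is a congruence subgroup. We fix $N\ge3$ such that $\Gamma(N)$ has image $G$ and $\sn(N)\in\Gamma^\circ$, and we set $N_0=6N|G|$.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a subgroup of finite index in $\SL_2(\Z)$, let $\ell_1\nmid N_0$ be a prime, and let $\eps>0$. Then for every bounded continuous function $\phi$ on $\Gamma\backslash\SL_2(\R)$,
\[
\mu_{q,y}(\phi)\longrightarrow\mu(\phi)\qquad\text{as } y\to0,\quad y\ge q^{-2+\eps},\quad \ell_1\nmid q .
\]
If $G$ is perfect, the condition $\ell_1\nmid q$ can be omitted.
\end{theorem}

Thus the optimal range holds for every $\Gamma$ when $q$ runs over the primes, or over the prime powers. The last assertion applies, for instance, when $\SL_2(\Z)$ acts on the $n\ge7$ cosets of $\Gamma$ through $A_n$ or $S_n$, since then $G=A_n$.

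We give two applications, one of the theorem and one of its proof. For $1\le Q<q$ and $(a,q)=1$, let $u/v<a/q<u'/v'$ be the closest fractions with denominators at most $Q$, and set $\gamma_Q(a/q)=\mat{u'}{u}{v'}{v}\in\SL_2(\Z)$.

\begin{corollary}\label{cor:farey}
Let $Q\to\infty$ with $Q\le q^{1-\eps}$, where $q$ is restricted as in Theorem~\ref{thm:main}. Then the matrices $\gamma_Q(a/q)$ with $0\le a<wq$ and $(a,q)=1$ equidistribute in $\Gamma\backslash\SL_2(\Z)$.
\end{corollary}

The second application concerns Hecke correspondences. Write $d_t=\mat t001$.

\begin{theorem}\label{thm:hecke}
There is $c=c(\Gamma)>0$ such that, for every squarefree $t$ coprime to $N_0$ and every congruence subgroup $\Delta$, the Laplacian on $(\Gamma\cap d_t^{-1}\Gamma d_t\cap\Delta)\backslash\Hh$ has no spectrum in $(0,c)$.
\end{theorem}

\subsection{Ideas of the proofs}
Suppose that $\mu_{q,y}(\phi)$ is not small for a function $\phi$ transforming by a nontrivial irreducible representation $\rho$ of $G$. The sample is invariant under $a\mapsto ta$, a fact also used in \cite{ELS}. Hence the same bias occurs for each translate $\rho_t$ of $\rho$ by $d_t$. We use the average over $t$ as an amplifier, in the spirit of Duke, Friedlander and Iwaniec \cite{DFI}, and we remove $\phi$ by the Cauchy-Schwarz inequality.

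Each sample point ends a vertical geodesic of length $\log(1/y)$. For $\alpha<2$ the number of points exceeds $y^{-1/2}$ by a power of $q$. Consequently many of these geodesics stay close for more than half of their length, either at the beginning or at the end. Moving alternately along these two relations, we construct a random matrix $\gamma$ on which all the $\rho_t$ are biased. It is spread over a ball of $\SL_2(\Z)$ with density at least $q^{-11}$, however many steps we use. The threshold is reminiscent of the density $1/2$ in Gromov's theory of random groups \cite{Gr}. The arithmetic input is a form of Linnik's basic lemma \cite{Li}; compare \cite{DS}.

It remains to show that the simultaneous bias is rarer than $q^{-11}$. This requires a spectral gap for tensor products of an unbounded number of the $\rho_t$. If $\rho$ has solvable image, we take $t$ composed of two primes and obtain a uniform gap. Otherwise we take $t$ squarefree and halve the number of factors repeatedly. This is similar to the passage from pairwise to joint uniformity in the work of Gowers and Viola \cite{GV}, and it gives a gap that is polynomial in the number of factors. Both cases end in a quantitative form of Ihara's lemma that is uniform in the prime (Lemma~\ref{lem:uniform}). To prove it, we improve an almost flat section by averaging it over a Hecke correspondence at a second, much larger prime. This resembles the local corrections in the theory of cosystolic expanders \cite{EK}.

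\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects the lemmas on horocycles and on flat bundles. In Section~\ref{sec:argument} we deduce Theorem~\ref{thm:main} from Theorems~\ref{thm:walk}, \ref{thm:perfect} and~\ref{thm:solvable}. The first of these is proved in Section~\ref{sec:walk}, and the other two in Section~\ref{sec:gaps}. Section~\ref{sec:applications} treats the applications, and Section~\ref{sec:conclusion} describes what remains open.

\subsection{Notation}
We write $\e(x)=\exp(2\pi ix)$, $L=\log q$, and $\tau(n)$ for the number of divisors of $n$. The Euclidean norm of a vector or matrix is $|\cdot|$, and $\|\cdot\|$ is the $L^2$-norm with respect to a probability measure. Implied constants, and the positive constants $c$ and $C$, may depend on $\Gamma$, $\ell_1$, $\eps$, the test function and the number $\beta$ in \eqref{eq:bias}.

All representations are unitary with finite image. If $\sigma$ is a representation of a congruence subgroup and $g\in\mathrm{GL}_2^+(\Q)$, then $\sigma^g(\gamma):=\sigma(g\gamma g^{-1})$ is a representation of a smaller congruence subgroup, and we set $\sigma_t:=\sigma^{d_t}$. We call $\sigma$ \emph{stable} if all its restrictions to congruence subgroups have the same image. Representations of $G$ are regarded as stable representations of $\Gamma(N)$.

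\section{Preliminary lemmas}\label{sec:prelim}

\subsection{Horocycles that are not too long}
The first lemma is standard.

\begin{lemma}\label{lem:short}
Let $\Gamma'$ have finite index in $\SL_2(\Z)$, with $\sn(N)\in\Gamma'$. There is $c>0$ with the following property. Let $\phi\in C_c^\infty(\Gamma'\backslash\SL_2(\R))$ have mean zero, and let $(a_0,q,N)=1$. Then for $y\le1$ the average of $\phi(\sn(a/q)\sa(y))$ over the $a\bmod Nq$ with $a\equiv a_0\bmod N$ and $(a,q)=1$ is
\[
\ll y^c+\tau(q)y^{c-1}/\varphi(q).
\]
\end{lemma}

\begin{proof}
Let $\widehat\phi(n)$ be the $n$-th Fourier coefficient of $x\mapsto\phi(\sn(x)\sa(y))$ on $\R/N\Z$. It is unchanged if $\phi$ is replaced by
\[
\Phi(g)=\frac1S\int_0^S\e(-nys/N)\,\phi(g\sn(s))\,ds .
\]
We apply the Cauchy-Schwarz inequality, the effective equidistribution of closed horocycles \cite{Sa,St}, and the polynomial mixing of the horocycle flow \cite{Ra}. This gives
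\[
|\widehat\phi(n)|^2\le\|\Phi\|^2+O(S^Cy^c)\ll S^{-c}+S^Cy^c.
\]
Take for $S$ a small power of $1/y$. The same bound holds for the derivatives of $\phi$, so two integrations by parts give $\widehat\phi(n)\ll y^c(1+|n|y)^{-2}$. The sum over a progression of $k$ equally spaced points of $\R/N\Z$ is therefore $k\widehat\phi(0)+O(y^{c-1})$. The lemma follows by M\"obius inversion over the divisors of $q$ that are coprime to $N$.
\end{proof}

\subsection{Flat bundles}
Let $Y$ be a hyperbolic surface of finite area, not necessarily connected. By a bundle we mean a flat unitary bundle $E$ on $Y$ with finite monodromy. We set
\[
\lambda(E):=\inf_{f\ne0}\frac{\|\nabla f\|^2}{\|f\|^2},\qquad \delta(E,E'):=\lambda(\Hom(E',E)),
\]
where $f$ runs over the sections of $E$ in the Sobolev space $W^{1,2}$. Thus $\lambda(E)$ is the bottom of the spectrum of the Laplacian. Below $1/4$ this spectrum is discrete. We write $\ad E$ for the bundle of traceless endomorphisms, and $\lambda(0)=\infty$.

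We say that $Y$ \emph{has gap} $c_0$ if $c_0\|f-\int f\|^2\le\|\nabla f\|^2$ for all functions $f$ on $Y$. Congruence surfaces have gap $3/16$, by Selberg's theorem \cite{Sel}. We shall also use the inequality of Araki and Yamagami \cite{AY},
\begin{equation}\label{eq:AY}
\big|(A^*A)^{1/2}-(B^*B)^{1/2}\big|\le\sqrt2\,|A-B|,
\end{equation}
which holds for any two matrices of the same size.

\begin{lemma}\label{lem:rank}
If $\rk E\ge2\rk E'$, then $\lambda(\ad E)\le4\lambda(E\otimes E')$.
\end{lemma}

\begin{proof}
Regard a section $f$ of $E\otimes E'$ as a map from the dual of $E'$ to $E$, and set $F=(ff^*)^{1/2}$. Then $|F|=|f|$, and $|\nabla F|^2\le2|\nabla f|^2$ by \eqref{eq:AY}. Since $F$ has rank at most $\rk E'$, its scalar part has squared norm $(\tr F)^2/\rk E\le|F|^2/2$. The traceless part of $F$ is the required section.
\end{proof}

\begin{lemma}\label{lem:mult}
If $Y$ has gap $c_0$, then a bundle of rank $d$ has fewer than $2d$ eigenvalues in $[0,c_0/8]$, counted with multiplicity.
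\end{lemma}

\begin{proof}
Let $f:\C^n\to E$ be given by $n$ orthonormal eigensections with such eigenvalues. Set $F=(f^*f)^{1/2}$ and $A=\int F$. Then $\|F\|^2=n$ and $\|\nabla F\|^2\le nc_0/4$, so that $|A|^2\ge3n/4$. On the other hand $A\ge0$ and $A^2\le\int F^2=1$. As $F$ has rank at most $d$, we get $|A|^2\le\tr A\le\sqrt{dn}$. Hence $n\le16d/9$.
\end{proof}

\begin{lemma}\label{lem:triangle}
Let $Y$ have gap $c_0$, and let $E_1,E_2,E_3$ have rank at most $d$ and satisfy $\lambda(\ad E_i)\ge c_0$. Let $\eta$ be sufficiently small. The following hold, with constants depending only on $c_0$ and $d$.
\begin{enumerate}
\item[(i)] If $\delta(E_1,E_2)<\eta$, then $\rk E_1=\rk E_2$, and $\Hom(E_2,E_1)$ has a section $p$ of operator norm at most $1$ with $\|\nabla p\|^2+\|1-p^*p\|^2\ll\eta$.
\item[(ii)] If also $\delta(E_2,E_3)<\eta$, then $\delta(E_1,E_3)\ll\eta$.
\end{enumerate}
\end{lemma}

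\begin{proof}
Choose a section $f$ with $\|f\|^2=\rk E_2$ and $\|\nabla f\|^2\ll\eta$. Apply the hypotheses to the scalar and traceless parts of $(f^*f)^{1/2}$. By \eqref{eq:AY} we find $\|(f^*f)^{1/2}-1\|^2\ll\eta$. So $f$ is injective somewhere, and by symmetry the ranks agree. Let $p$ be the nearest point to $f$ in the convex set of operators of norm at most $1$. This operation is $1$-Lipschitz and truncates the singular values at $1$, which proves (i). For (ii), compose two such sections.
\end{proof}

For a representation $\sigma$ of a congruence subgroup, we let $\lambda(\sigma)$ be the infimum of $\lambda(E)$ over the associated bundles on all surfaces $\Delta\backslash\Hh$, where $\Delta\subseteq\Gamma(N)$ is a congruence subgroup on which $\sigma$ is defined. We define $\delta(\sigma,\sigma')$ likewise. Then $\lambda(\sigma^g)=\lambda(\sigma)$, and the preceding lemmas apply at every common level. The next statement also follows from the work of Bourgain and Varj\'u \cite{BV}.

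\begin{lemma}\label{lem:fixed}
If no congruence subgroup fixes a nonzero vector of $\sigma$, then $\lambda(\sigma)>0$. In particular, $\lambda(\ad\sigma)>0$ if $\sigma$ is stable and irreducible.
\end{lemma}

\begin{proof}
The span of the eigensections on $\Gamma(M)\backslash\Hh$ with eigenvalue at most $3/128$ increases as $M$ becomes more divisible. By Lemma~\ref{lem:mult} it is eventually constant, and by hypothesis it does not involve the eigenvalue $0$.
\end{proof}

\subsection{Lattice points}

\begin{lemma}\label{lem:lattice}
For $X\ge2$ there is a function $W\ge0$ on $\SL_2(\Z)$, equal to $1$ for $|\gamma|\le X$, such that $\sum_\gamma W(\gamma)\ll X^2$ and
\[
\Big|\sum_{\gamma\in\Delta}W(\gamma)\langle\pi(\gamma)v,v\rangle\Big|\ll X^{2-2\lambda}.
\]
Here $\Delta\subseteq\Gamma(N)$ is any congruence subgroup, $\pi$ is a representation whose bundle $E$ on $\Delta\backslash\Hh$ satisfies $\lambda(E)\ge\lambda$ with $0\le\lambda\le3/16$, and $|v|=1$. The constants are absolute.
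\end{lemma}

\begin{proof}
Fix a small disc $D$ about $2i$ whose translates under $\mathrm{PSL}_2(\Z)$ are disjoint. Let $\exp(r)=CX^2$, and let $W(\gamma)$ be the proportion of pairs $(z,z')\in D^2$ with $\dist(z,\gamma z')\le r$. Up to a constant, the sum is a matrix coefficient of the operator of integration over balls of radius $r$, taken at the section that equals $v$ on $D$ and vanishes off $\Delta D$. (Here we use the unnormalized area.) By the Selberg transform this operator has norm $\ll\exp(sr)$, where $s(1-s)=\lambda$ and $s\ge3/4$. Finally, $s\le1-\lambda$.
\end{proof}

\subsection{Ihara's lemma}
We quote two results. The first is the congruence subgroup property of $\SL_2(\Z[1/\ell])$, due to Mennicke \cite{Me} and Serre \cite{Ser}: every subgroup of finite index contains a principal congruence subgroup. The second is due to Calegari, Dimitrov and Tang \cite[Lemma~4.6.3]{CDT}: if $\ell\nmid N$ and $n$ are primes, and $\chi,\chi'':\Gamma(N)\to\Z/n\Z$ are homomorphisms such that $\chi^{d_\ell}=\chi''$ on $\Gamma(N)\cap\Gamma_1(\ell)$, then $\chi$ and $\chi''$ vanish on a congruence subgroup. We need it only for $\ell\ge5$ and $\ell\ne n$. The first part of the following proof goes back to Serre's letter in \cite{Th}. In this lemma and in Lemma~\ref{lem:uniform}, the level $N\ge3$ is arbitrary.

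\begin{lemma}\label{lem:ihara}
Let $\sigma$ be a nontrivial, stable, irreducible representation of $\Gamma(N)$ with image $G_\sigma$. Let $\ell\nmid6N|G_\sigma|$ be prime and $h=\sv(N/\ell)$. Then $\sigma^h$ and $\sigma$ are not isomorphic on any congruence subgroup.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the principal congruence subgroup of level $N$ in $\SL_2(\Z[1/\ell])$. The group generated by $\Gamma(N)$ and $h$ is dense in $\SL_2(\Q_\ell)$, since $\SL_2(\Z_\ell)$ is a maximal subgroup. It contains $\Lambda\cap\SL_2(\Z_\ell)=\Gamma(N)$, so it equals $\Lambda$. If the lemma fails, then every $g\in\Lambda$ satisfies $\sigma^g\cong\sigma$ on some congruence subgroup.

By Schur's lemma the intertwiner is unique up to a scalar, and by stability it normalizes $G_\sigma$. We obtain a homomorphism $\Lambda\to\operatorname{Aut}(G_\sigma)$, which must be trivial on some $\Gamma(M)$. Thus $G_\sigma$ is abelian, and $\sigma$ is a character.

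Let $\chi$ be a power of $\sigma$ of prime order $n$, and let $\chi'$ be the restriction of $\chi^{d_\ell}$ to $\Gamma(N\ell)$. As $d_\ell$ normalizes $\Lambda$, the quotient $\chi'^\gamma/\chi'$ is a congruence character of exponent $n$ for every $\gamma\in\Gamma(N)$. Such a character is trivial on the pro-$\ell$ factor of the closure of $\Gamma(N\ell)$, so it is invariant under conjugation by $\Gamma(N)$. Hence $\gamma\mapsto\chi'^\gamma/\chi'$ is a homomorphism on the perfect group $\SL_2(\F_\ell)$, and $\chi'$ is invariant.

Since $\SL_2(\F_\ell)$ also has trivial Schur multiplier, $\chi'$ extends to a character $\chi''$ of $\Gamma(N)$ of exponent $n$. It agrees with $\chi^{d_\ell}$ on $\Gamma(N)\cap\Gamma_1(\ell)$, in which $\Gamma(N\ell)$ has index $\ell\ne n$. By the result quoted above, $\chi$ is a congruence character. This contradicts stability.
\end{proof}

\section{The argument for the equidistribution theorem}\label{sec:argument}
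We first state the three auxiliary results. Let $\rho$ be a nontrivial irreducible representation of $G$ on a space $V$. Let $\phi:\SL_2(\R)\to V$ be smooth and compactly supported modulo $\Gamma(N)$, with $|\phi|\le1$ and
\begin{equation}\label{eq:equivariant}
\phi(\gamma g)=\rho(\gamma)\phi(g)\qquad(\gamma\in\Gamma(N)).
\end{equation}
Set $\Acal=\{0\le a<Nq:(a,q)=1\}$ and $g_a=\sn(a/q)\sa(y)$. For a fixed $\beta>0$ we consider the hypothesis
\begin{equation}\label{eq:bias}
q^{-2+\eps}\le y\le q^{-1-\eps},\qquad\big|\E_{a\in\Acal}\,\phi(g_a)\big|\ge\beta .
\end{equation}

\begin{theorem}\label{thm:walk}
Assume \eqref{eq:bias}, with $q$ sufficiently large. Let $R\le q^{\eps/4}$ be coprime to $Nq$, and let $1\le m\le L^{1/4}$. Then there are a unit vector $v\in V$ and a positive measure $\nu$ of mass at most $1$ on $\Delta=\Gamma(N)\cap\Gamma_0(NR)$ such that, with $H=q^2y/R^2$,
\begin{enumerate}
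\item[(i)] $\nu$ is supported on $|\gamma|\le q^4H^m$, and $\nu(\gamma)\le q^3H^{-2m}$ for all $\gamma$;
\item[(ii)] $\operatorname{Re}\sum_\gamma\nu(\gamma)\langle\rho_t(\gamma)v,v\rangle\ge\frac12(\beta/2)^{2m}$ for every $t\mid R$.
\end{enumerate}
\end{theorem}

Let $P$ be the last term of the derived series of $G$. Then $P$ is perfect and $G/P$ is solvable. For a finite set $J$ of positive integers, the maps $\gamma\mapsto d_t\gamma d_t^{-1}$, $t\in J$, give a homomorphism from a congruence subgroup to $G^J$. In this way $\lambda(\pi)$ is defined for every representation $\pi$ of $G^J$.

\begin{theorem}\label{thm:perfect}
Let $J$ consist of squarefree integers coprime to $N_0$. If $\pi$ is a representation of $G^J$ without nonzero $P^J$-invariant vectors, then $\lambda(\pi)\gg|J|^{-5}$.
\end{theorem}

\begin{theorem}\label{thm:solvable}
There is a multiple $N_1$ of $N_0\ell_1^2$ with the following property. Let $\ell_2\nmid N_1$ be prime, and let $J$ consist of integers $\ell_1^i\ell_2^k$ with $i,k\ge1$. If $\pi$ is a representation of $(G/P)^J$ without nonzero invariant vectors, then $\lambda(\pi)\gg1$, uniformly in $\ell_2$, $J$ and $\pi$.
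\end{theorem}

\subsection{Reduction to a nontrivial representation}
To prove Theorem~\ref{thm:main} we may replace $\Gamma$ by $\Gamma^\circ\cap\Gamma(N)$, and we may assume that $\eps$ is small. It suffices to treat smooth test functions of compact support. Lemma~\ref{lem:short} and its proof apply equally to such a function minus its mean. They settle the range $y\ge q^{-1-\eps}$.

Let $y\le q^{-1-\eps}$, and suppose first that the test function $\phi$ is invariant under $\Gamma(N)$. We average \eqref{eq:flip} over the pairs $a,d\bmod Nq$ with $ad\equiv1\bmod q$, and we fix the class $\gamma_0$ of $\mat abqd$ modulo $N$. For a given $d$, the $N$ choices of $a$ produce each class with bottom row $(q,d)$ exactly once. So $d$ runs once over the residues modulo $Nq$ that are coprime to $q$ and lie in a fixed class modulo $N$. Since $q^{-1}\le1/(q^2y)\le q^{-\eps}$, the assertion follows from Lemma~\ref{lem:short} applied to $g\mapsto\phi\big(\gamma_0g\mat01{-1}0\big)$.

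A general test function is the sum of a $\Gamma(N)$-invariant function and of coordinates of functions satisfying \eqref{eq:equivariant}. It remains to show that \eqref{eq:bias} is impossible for large $q$.

\subsection{Theorems~\ref{thm:walk}, \ref{thm:perfect} and \ref{thm:solvable} imply Theorem~\ref{thm:main}}
Assume \eqref{eq:bias}. Let $\Tcal$ be a set of $T$ divisors of $R$, and define the amplifier
\[
\Psi(\gamma):=\frac1T\sum_{t\in\Tcal}\langle\rho_t(\gamma)v,v\rangle .
\]
For an integer $j\le T$, the function $|\Psi|^{2j}$ is an average of matrix coefficients of the representations
\begin{equation}\label{eq:tensor}
\rho_{t_1}\otimes\dots\otimes\rho_{t_j}\otimes\overline{\rho}_{t_{j+1}}\otimes\dots\otimes\overline{\rho}_{t_{2j}}.
\end{equation}
The proportion of tuples in which no entry occurs exactly once is at most $\binom Tj(j/T)^{2j}\le(3j/T)^j$. Let $\lambda\le3/16$ be a lower bound for the bottom of the spectrum of \eqref{eq:tensor} over all other tuples. We combine H\"older's inequality, Theorem~\ref{thm:walk} and Lemma~\ref{lem:lattice} with $X=q^4H^m$. Since $H\ge q^{\eps/2}$, we obtain
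\begin{equation}\label{eq:final}
(\beta/4)^{4mj}\le\sum_\gamma\nu(\gamma)|\Psi(\gamma)|^{2j}
\le\frac{q^3}{H^{2m}}\sum_{\gamma\in\Delta}W(\gamma)|\Psi(\gamma)|^{2j}
\ll q^{11}\Big\{\Big(\frac{3j}T\Big)^j+q^{-\eps m\lambda}\Big\}.
\end{equation}
Let $J$ be the set of entries of one of these other tuples. Then \eqref{eq:tensor} is a representation of $G^J$ whose restriction to one of the factors is a multiple of $\rho$ or of $\overline\rho$. Let $K$ be a large constant.

\subsubsection{The case in which $\rho$ is nontrivial on $P$}
As $P$ is normal, $\rho$ has no nonzero $P$-invariant vectors. Let $R\le q^{\eps/4}$ be the product of as many as possible of the first primes not dividing $N_0q$. These primes are $O(L)$. Let $\Tcal$ consist of all divisors of $R$, so that $\log T\gg L/\log L$. Take
\[
j=\lceil K\log L\rceil,\qquad m=\lceil(\log L)^6\rceil .
\]
Theorem~\ref{thm:perfect} gives $\lambda\gg j^{-5}$, so that $m\lambda\to\infty$. Moreover $(3j/T)^j\le q^{-cK}$. The right side of \eqref{eq:final} is therefore $O(q^{-1})$ if $K$ is large, whereas the left side is $q^{-o(1)}$. This is a contradiction. No condition on $q$ has been used, and this is the only case if $G$ is perfect.

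\subsubsection{The case in which $\rho$ is trivial on $P$}
Here $\ell_1\nmid q$. Let $\ell_2\ll L$ be the least prime not dividing $N_1q$. Let $\Tcal$ consist of the numbers $\ell_1^i\ell_2^k$ with $i,k\ge1$ and $\ell_1^i,\ell_2^k\le q^{\eps/8}$, and let $R$ be the largest of them. Then $T\gg L^2/\log L$. Take
\[
j=\lceil KL/\log L\rceil,\qquad m=\lceil K\rceil .
\]
Theorem~\ref{thm:solvable} gives $\lambda\gg1$, and $(3j/T)^j\le L^{-j/2}\le q^{-K/2}$ for large $q$. We reach the same contradiction, and Theorem~\ref{thm:main} follows.

\section{The random product}\label{sec:walk}
In this section we prove Theorem~\ref{thm:walk}. Set $Z=\exp(\sqrt L)$. Note that $q^{\eps/2}\le H\le q^{1-\eps}$, $qy\le q^{-\eps}$ and $Z^m=q^{o(1)}$.

\subsection{Close pairs}
It is essential that the next estimate loses no power of $R$.

\begin{lemma}\label{lem:pairs}
Let $0<\xi<1$. The number of pairs $a\ne a'$ in $\Acal$ for which some $b\in g_a^{-1}\Delta g_{a'}$ satisfies $|b_{12}|\le1/R$ and $|b_{21}|\le\xi qy$ is $O(\xi qHL^2)$.
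\end{lemma}

\begin{proof}
Write $b=g_a^{-1}\gamma g_{a'}$ with $\gamma=\mat ABCD$; in this proof $C$ denotes this entry. Then
\[
b=\begin{pmatrix}n_1/q&k/(q^2y)\\Cy&n_2/q\end{pmatrix},
\]
where $n_1=qA-aC$, $n_2=qD+a'C$ and $k=q^2B+qAa'-qDa-Caa'$. We have
\[
n_1n_2=q^2+Ck,\qquad R\mid C,\qquad|C|\le\xi q,\qquad|k|\le HR.
\]
If $C=0$, then $qyb_{12}$ is a nonzero integer, which is impossible. Hence $f=(C,q)$ is a proper divisor of $q$. Since $(aa',q)=1$, also $(k,q)=f$, and in particular $k\ne0$. Moreover $f$ divides $n_1$ and $n_2$.

Write $C=fC'$, $k=fk'$ and $q=fq'$. Given $C'$ and $k'$, there are at most $2\tau(q'^2+C'k')$ matrices $b$. Given $b$, the congruence $aC\equiv-n_1\bmod q$ leaves at most $Nf$ values of $a$, and $\Delta g_{a'}=\Delta g_ab$ then determines $a'$. The number of pairs is therefore
\[
\ll\sum_{f\mid q}f\sum_{\substack{0<|C'|\le\xi q/f\\R\mid C',\ (C',q')=1}}\ \sum_{0<|k'|\le HR/f}\tau(q'^2+C'k').
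\]
Here $|C'k'|\le q'^2q^{-\eps}$. For $f\le q^{\eps/4}$ the inner sum runs over at least $q^{\eps/4}$ terms of a reduced progression, and it is $O(HRL/f)$ by Shiu's bound for the divisor function in short progressions \cite{Sh}. For larger $f$ it is $O(HRq^{\eps/8}/f)$ by the divisor bound. The sum over $C'$ has at most $2\xi q/(fR)$ terms, and the lemma follows from $\sum_{f\mid q}1/f\ll L$.
\end{proof}

\subsection{Two partitions}
We cut $[0,Nq)$ into intervals of length between $H$ and $2H$. Each contains at least $H/L$ elements of $\Acal$. This is the first partition.

For the second, let $\Acal_0$ be the set of $a\in\Acal$ for which the lattice $\Z^2g_a$ has a nonzero vector shorter than $1/Z$. Such a vector gives integers $n,k$ with
\[
0<|n|\le y^{-1/2}/Z,\qquad|k|\le qy^{1/2}/Z,\qquad na\equiv k\bmod q.
\]
As $|n|<q$, we have $k\ne0$. The congruence has at most $N(n,q)$ solutions $a$, and none unless $(n,q)\mid k$. Hence $|\Acal_0|\ll q/Z^2$. Each $a\in\Acal_0$ forms a class by itself, and we set $\gamma_a=1$.

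For $0<\kappa\le1/2$ let $B(\kappa)$ be the set of $b\in\SL_2(\R)$ with
\[
|b_{11}-1|\le\kappa,\qquad|b_{22}-1|\le\kappa,\qquad|b_{12}|\le\kappa/R,\qquad|b_{21}|\le\kappa qy.
\]
It is symmetric, it has volume $\asymp_\kappa qy/R$, and $B(\kappa/10)^2\subseteq B(\kappa)$. The constant $\kappa$ will be chosen in terms of $\beta$ and $\phi$.

For $a\notin\Acal_0$ the coset $\SL_2(\Z)g_a$ meets a ball $|g|\ll Z$, which has volume $O(Z^2)$. A maximal packing by translates of $B(\kappa/100)$ shows that this ball is covered by $O(Z^2R/(qy))$ sets $gB(\kappa/10)$. The index of $\Delta$ is $O(RL)$, and $R^2/(qy)=q/H$. We can therefore divide $\Acal\setminus\Acal_0$ into at most $Z^3q/H$ classes, and choose $\gamma_a\in\Delta$, so that the points $\omega_a=\gamma_ag_a$ satisfy
\[
b(a,a'):=\omega_a^{-1}\omega_{a'}\in B(\kappa)
\]
whenever $a$ and $a'$ are in the same class. We set $r(a,a')=b(a,a')_{21}/(qy)$, so that $|r(a,a')|\le1$.

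\subsection{Removing the test function by Cauchy-Schwarz}
Let $v$ be the unit vector in the direction of $\E_a\phi(g_a)$. For $t\mid R$ set $\phi_t(g)=\phi(\sa(t)g\sa(t)^{-1})$. This function transforms under $\Delta$ by $\rho_t$, and $\phi_t(g_a)=\phi(\sn(ta/q)\sa(y))$. Multiplication by $t$ permutes $\Acal$ modulo $Nq$, and $\rho(\sn(N))=1$. Hence
\begin{equation}\label{eq:biast}
\E_a\langle\phi_t(\omega_a),\rho_t(\gamma_a)v\rangle=\E_a\langle\phi_t(g_a),v\rangle\ge\beta .
\end{equation}
The set $\sa(t)B(\kappa)\sa(t)^{-1}$ lies within $O(\kappa)$ of the identity. We fix $\kappa$ so small that $\phi_t(\omega_a)$ varies by at most $\beta/2$ on each class.

On $L^2(\Acal,V)$, let $\mathsf E$ and $\mathsf E'$ be the operators of averaging over the intervals and over the classes. Let $U_t$ be multiplication by $\rho_t(\gamma_a)$, and regard $v$ as a constant function. By \eqref{eq:biast} and the Cauchy-Schwarz inequality, $\|\mathsf E'U_tv\|\ge\beta/2$. The operator $\mathsf M_t=\mathsf EU_t^*\mathsf E'U_t\mathsf E$ is positive, so that
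\[
\langle\mathsf M_t^mv,v\rangle\ge\langle\mathsf M_tv,v\rangle^m\ge(\beta/2)^{2m}.
\]

We expand the left side as a random walk. Choose $a_1$ uniformly in $\Acal$. For each $i$, choose $a_i'$ uniformly in the class of $a_i$, and then $a_{i+1}$ uniformly in the interval of $a_i'$. Each of these variables is uniform in $\Acal$. We obtain
\begin{equation}\label{eq:walkbias}
\E\langle\rho_t(\gamma)v,v\rangle\ge(\beta/2)^{2m},\qquad
\gamma:=\gamma_{a_1}^{-1}\gamma_{a_1'}\cdots\gamma_{a_m}^{-1}\gamma_{a_m'},
\end{equation}
and the law of $\gamma$ does not depend on $t$.

Set $h_i=a_{i+1}-a_i'$, $r_i=r(a_i,a_i')$ and $b_i=\sa(qy)b(a_i,a_i')\sa(qy)^{-1}$. The matrix $b_i$ is bounded and has lower left entry $r_i$. From the identities $\gamma_a^{-1}\gamma_{a'}=g_ab(a,a')g_{a'}^{-1}$ and $g_{a_i'}^{-1}g_{a_{i+1}}=\sn(h_i/(qy))$ we get
\begin{equation}\label{eq:word}
\gamma=g_{a_1}\sa(qy)^{-1}\,M_1\,\sa(qy)g_{a_m'}^{-1},\qquad
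M_i:=b_i\sn(h_i)b_{i+1}\cdots\sn(h_{m-1})b_m .
\end{equation}
Since $|h_i|\le2H$, $|g_a|\le q$ and $1/(qy)\le q$, it follows that $|\gamma|\le q^4H^m$.

\subsection{Good walks}
We call a walk good if the following hold for every $i$.
\begin{enumerate}
\item[(a)] The class of $a_i$ has at least $H/Z^5$ elements.
\item[(b)] $|r_i|\ge Z^{-7}$.
\item[(c)] $|h_i|\ge H/Z^2$, if $i<m$.
\item[(d)] The class of $a_i'$ has at most $Z^{19}$ elements $a''$ with $|r(a_i',a'')|\le Z^{17}/H$.
\end{enumerate}
Recall that $|\Acal|\gg q/L$. Condition (a) excludes $O(q/Z^2)$ values of $a_i$. By Lemma~\ref{lem:pairs}, the probability that (a) holds and (b) fails is
\[
\ll\frac{Z^5}{H|\Acal|}\big(|\Acal|+Z^{-7}qHL^2\big)\ll\frac1Z .
\]
Condition (c) fails with probability $O(L/Z^2)$. The number in (d) has mean $O(Z^{17}L^3)$, again by Lemma~\ref{lem:pairs}, and Markov's inequality applies. Altogether the walk is good with probability $1-O(m/Z)$.

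Let $\nu(\gamma_0)$ be the probability that the walk is good and $\gamma=\gamma_0$. As $m\le L^{1/4}$, we have $m/Z=o((\beta/2)^{2m})$. So \eqref{eq:walkbias} gives part (ii) of the theorem.

\subsection{Completion of the proof of Theorem~\ref{thm:walk}}
We show that a good walk is almost determined by $\gamma$. Let $x_i=M_i(\infty)$, for the action by M\"obius transformations. For a good walk we have $|b_i(\infty)|\le2Z^7$, and
\[
|b_i(z)-b_i(\infty)|=\frac1{|r_i|\,|r_iz+(b_i)_{22}|}\le\frac{4Z^{16}}H\qquad\Big(|z|\ge\frac H{2Z^2}\Big).
\]
Since $x_m=b_m(\infty)$ and $x_i=b_i(h_i+x_{i+1})$, downward induction gives
\begin{equation}\label{eq:xi}
|x_i|\le3Z^7,\qquad|x_i-b_i(\infty)|\le4Z^{16}/H .
\end{equation}

Fix $\gamma$, $a_1$ and $a_m'$. By \eqref{eq:word} they determine $M_1$. Suppose that $a_i$ and $M_i$ are known, and let $a_i'$ and $a_i''$ be two possible next vertices of good walks, with matrices $b_i$ and $\tilde b_i$. Then $r(a_i',a_i'')$ is the lower left entry of $b_i^{-1}\tilde b_i$, so that by \eqref{eq:xi}
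\[
|r(a_i',a_i'')|=|r_i\tilde r_i|\,|b_i(\infty)-\tilde b_i(\infty)|\le Z^{17}/H .
\]
By (d) there are at most $Z^{19}$ choices of $a_i'$. Once it is chosen, we know $b_i$ and hence $h_i+x_{i+1}$. By \eqref{eq:xi} this leaves at most $7Z^7$ choices of the integer $h_i$. Each of them determines $a_{i+1}$ and $M_{i+1}$.

Thus at most $|\Acal|^2Z^{27m}$ good walks give the same $\gamma$. Each has probability at most $|\Acal|^{-1}(Z^5/H)^m(L/H)^{m-1}$. Therefore
\[
\nu(\gamma)\le|\Acal|HZ^{33m}H^{-2m}\le q^3H^{-2m},
\]
which completes the proof.

\section{The spectral gaps}\label{sec:gaps}

\subsection{A uniform version of Ihara's lemma}

\begin{lemma}\label{lem:uniform}
Let $\sigma$ be as in Lemma~\ref{lem:ihara}. Then $\delta_\ell:=\delta(\sigma,\sigma^{\sv(N/\ell)})\gg_\sigma1$ for all primes $\ell\nmid6N|G_\sigma|$.
\end{lemma}

\begin{proof}
In this proof the constants depend only on $\sigma$. Each $\delta_\ell$ is positive, by Lemmas~\ref{lem:ihara} and~\ref{lem:fixed}. Suppose that $\delta_\ell\to0$ along a sequence of primes. Fix a member $\ell$ of the sequence for which $\delta=\delta_\ell$ is small, and set $h=\sv(N/\ell)$. We shall prove that $\delta\ll\delta^2$, which is a contradiction.

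We first construct a section $f$ of $\Hom(\sigma^h,\sigma)$ such that
\begin{equation}\label{eq:sparse}
|f|\le2,\qquad\Pb(|f|<1/2)\ll\delta,\qquad\|\nabla f\|^2\ll\delta,\qquad\int|\nabla f|\ll\delta .
\end{equation}
Choose a section $f_0$, of some level $M$ divisible by $N\ell^2$, with $\|f_0\|=1$ and $\|\nabla f_0\|^2\le2\delta$. By Selberg's theorem applied to $|f_0|$, its values lie in the shell $1/2\le|A|\le2$ with probability at least $1/2$.

The monodromy acts on matrices $A$ through the fixed finite group $G_\sigma\times G_\sigma$. For each orbit $\mathcal O$ in the shell, choose $r>0$ such that the closed balls of radius $3r$ about its points are disjoint. Finitely many of the $r$-neighbourhoods of these orbits cover the shell. For one of them, the function $D=\dist(f_0,\mathcal O)$ is at most $r$ with probability $\gg1$. It is a function on $\Gamma(M)\backslash\Hh$ with $\|\nabla D\|^2\le2\delta$. So its variance is $O(\delta)$, and $\Pb(D\ge2r)\ll\delta$.

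Let $\zeta$ be a Lipschitz cutoff that equals $1$ on $[0,2r]$ and $0$ on $[3r,\infty)$. Let $f$ be $\zeta(D)$ times the point of $\mathcal O$ nearest to $f_0$. Then $|\nabla f|\ll|\nabla f_0|$, and $\nabla f=0$ almost everywhere on the set $D<2r$. The Cauchy-Schwarz inequality gives \eqref{eq:sparse}.

Now let $\ell'\nmid M$ be a later member of the sequence, and let $g$ run over representatives of $\Gamma(M)\backslash\Gamma(M)\sv(M/\ell')\Gamma(M)$. Both $g$ and $hgh^{-1}$ belong to $\SL_2(\Z[1/\ell'])$ and are congruent to $1$ modulo $N$. They lie in the double coset of $\sv(N/\ell')$ under $\SL_2(\Z_{\ell'})$, and hence, by strong approximation, in its double coset under $\Gamma(N)$. Therefore
\[
\delta(\sigma,\sigma^g)=\delta(\sigma^h,\sigma^{hg})=\delta_{\ell'}.
\]
Let $p_g$ and $p_g'$ be the sections of $\Hom(\sigma^g,\sigma)$ and $\Hom(\sigma^{hg},\sigma^h)$ given by Lemma~\ref{lem:triangle}(i). Then
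\[
f_g(z):=p_g(z)f(gz)p_g'(z)^*
\]
is again a section of $\Hom(\sigma^h,\sigma)$, at a higher level. It satisfies $\|f_g\|\gg1$ and $\|\nabla f_g\|^2\ll\delta+\delta_{\ell'}$.

At a common level, each $f_g$ therefore has a projection of norm $\gg1$ to the space of eigenvalues at most $3/128$. By Lemma~\ref{lem:mult} this space has bounded dimension. So it contains a unit vector $u$ with $\E_g|\langle f_g,u\rangle|\gg1$. Consequently there are numbers $c_g$ of modulus $1$ such that $\tilde f=\E_gc_gf_g$ has $\|\tilde f\|\gg1$. On the other hand,
\[
\|\nabla\tilde f\|\le\big\|T_{\ell'}|\nabla f|\big\|+O(\delta_{\ell'}^{1/2}),\qquad T_{\ell'}F(z):=\E_gF(gz).
\]
As $\ell'\to\infty$, the Hecke operators $T_{\ell'}$ converge on $L^2(\Gamma(M)\backslash\Hh)$ to the projection onto the constants \cite{COU}. Letting $\ell'$ tend to infinity along the sequence, we obtain from the definition of $\delta$ and from \eqref{eq:sparse} that
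\[
\delta\ll\Big(\int|\nabla f|\Big)^2\ll\delta^2 .\qedhere
\]
\end{proof}

\subsection{Two translates}

\begin{lemma}\label{lem:two}
Let $t\ne t'$ be squarefree and coprime to $N_0$, and let $\sigma,\sigma'$ be irreducible representations of $G$, not both trivial. Then $\lambda(\sigma_t\otimes\sigma'_{t'})\gg1$.
\end{lemma}

\begin{proof}
If one of the representations is trivial, this is Lemma~\ref{lem:fixed}. Otherwise we may assume that a prime $\ell$ divides $t'$ but not $t$. Choose a multiple $k$ of $t$ with $k\equiv1\bmod\ell$, and set $u=\sv(Nkt'/\ell)$. Then
\[
d_tud_t^{-1}\in\Gamma(N),\qquad d_{t'}ud_{t'}^{-1}\in\Gamma(N)h,\qquad h=\sv(N/\ell).
\]
Thus conjugation by $u$ preserves $\overline\sigma_t$ and takes $\sigma'_{t'}$ to $(\sigma'^h)_{t'}$. If $\lambda(\sigma_t\otimes\sigma'_{t'})<\eta$, then $\delta(\overline\sigma_t,\sigma'_{t'})$ and $\delta(\overline\sigma_t,(\sigma'^h)_{t'})$ are both less than $\eta$. Lemma~\ref{lem:triangle}(ii) gives $\delta(\sigma',\sigma'^h)\ll\eta$. For small $\eta$ this contradicts Lemma~\ref{lem:uniform}.
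\end{proof}

\subsection{Proof of Theorem~\ref{thm:perfect}}
Let $\Delta\subseteq\Gamma(N)$ be a congruence subgroup on which the homomorphism to $G^J$ is defined, and let $\Ycal=\Delta\backslash(\Hh\times G^J)$. The group $G^J$ acts freely on $\Ycal$. A representation of a subgroup $K\subseteq G^J$ defines a bundle on $\Ycal/K$. Since $P$ is perfect, each of its nontrivial irreducible representations has dimension at least $2$.

Let $\Lambda_n$ be the least value of $\lambda$ over the bundles on $\Ycal/P^J$ given by irreducible representations with at least one and at most $n$ nontrivial factors. It suffices to show that $\Lambda_n\gg n^{-5}$.

Consider a representation with exactly $n\ge3$ nontrivial factors. Let $E$ be the product of the $\lfloor n/2\rfloor+1$ factors of largest dimension, and let $E'$ be the product of the others. Then $\rk E\ge2\rk E'$, and every constituent of $\ad E$ is nontrivial by Schur's lemma. Lemma~\ref{lem:rank} gives
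\[
\Lambda_{\lfloor n/2\rfloor+1}\le4\Lambda_n .
\]
Since $\lfloor n/2\rfloor+1\le3n/4$ and $(4/3)^5>4$, we obtain $\Lambda_n\ge n^{-5}\Lambda_2$.

It remains to bound $\Lambda_2$. Let $I\subseteq J$ have one or two elements, and let $G^{(i)}$ be the derived series of $G$, with $G^{(s)}=P$. Set $K_i=P^I\times(G^{(i)})^{J\setminus I}$. Let $\eta_i$ be the least value of $\lambda$ over the bundles on $\Ycal/K_i$ given by nontrivial irreducible representations $\theta$ of $P^I$.

The group $K_i/K_{i+1}$ is abelian. So the sections of $\theta$ on $\Ycal/K_{i+1}$ decompose into sections of the bundles $\theta\otimes\psi$ on $\Ycal/K_i$, where $\psi$ runs over its characters. As $\dim\theta\ge2$, Lemma~\ref{lem:rank} gives $\eta_i\le4\eta_{i+1}$.

Finally, the coordinates of a section of $\theta$ on $\Ycal/K_0$ are functions on $\Ycal/G^{J\setminus I}$ that are orthogonal to the $G^I$-invariant functions. Hence $\eta_0\gg1$ by Lemmas~\ref{lem:two} and~\ref{lem:fixed}. It follows that $\eta_s\gg1$ for every $I$, that is, $\Lambda_2\gg1$.

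\subsection{Products of characters}
Set $h_1=\sv(N/\ell_1)$. By Lemma~\ref{lem:ihara}, for each nontrivial character $\chi$ of $G$ the character $\chi'=\chi/\chi^{h_1}$ is nontrivial on every congruence subgroup. We fix a multiple $N_1$ of $N_0\ell_1^2$ such that all the $\chi'$ are stable on $\Gamma(N_1)$.

\begin{lemma}\label{lem:characters}
Theorem~\ref{thm:solvable} holds when $\pi$ is a character.
\end{lemma}

\begin{proof}
After discarding trivial factors we may write $\pi=\prod_{t\in J}(\chi^{(t)})_t$, where the $\chi^{(t)}$ are nontrivial characters of $G$. Let $t_0=\ell_1^{i_0}\ell_2^{k_0}$ be the element of $J$ with $(i_0,k_0)$ lexicographically largest, and let $\chi=\chi^{(t_0)}$. Choose a large multiple $n$ of $\ell_1-1$, and set
\[
u_1=\sv(N\ell_1^{i_0-1}\ell_2^{k_0+n}),\qquad u_2=\sv(N_1\ell_1^{i_0}\ell_2^{k_0-1}).
\]
Recall that $d_t\sv(x)d_t^{-1}=\sv(x/t)$. In $\pi_1=\pi/\pi^{u_1}$ all factors with $t=\ell_1^i\ell_2^k$ and $i<i_0$ cancel. Each remaining factor is the translate by $d_t$ of a character of $\Gamma(N_1)$, and the factor at $t_0$ is $\chi'_{t_0}$. In $\pi_2=\pi_1/\pi_1^{u_2}$ the factors with $k<k_0$ cancel as well, so that
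\[
\pi_2=\big(\chi'/\chi'^{\,\sv(N_1/\ell_2)}\big)_{t_0}.
\]
Lemma~\ref{lem:uniform}, at level $N_1$, gives $\lambda(\pi_2)\gg1$. If $\lambda(\pi)<\eta$ with $\eta$ small, then two applications of Lemma~\ref{lem:triangle}(ii) give $\lambda(\pi_2)\ll\eta$. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:solvable}}
For a solvable quotient $S$ of $G$, let $\Ycal_S=\Delta\backslash(\Hh\times S^J)$. We show by induction on the derived length of $S$ that $\Ycal_S$ has a gap independent of $\Delta$, $\ell_2$ and $J$. The case $S=G/P$ implies the theorem, and the case $S=1$ is Selberg's theorem.

Let $A$ be the last nontrivial derived subgroup of $S$, and let $c_0$ be a gap for $\Ycal_{S/A}=\Ycal_S/A^J$. By a weight we mean a character of the abelian group $A^J$. The functions on $\Ycal_S$ of a given weight are the sections of a line bundle on $\Ycal_{S/A}$. By Lemma~\ref{lem:mult}, each weight occurs at most once among the eigenfunctions with eigenvalue at most $c_0/8$.

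Suppose that $\Ycal_S$ has an eigenfunction of mean zero with eigenvalue less than a small number $\eta$. Choose an irreducible $S^J$-space $\bigotimes_t\sigma^{(t)}$ of such eigenfunctions. It is nontrivial by Selberg's theorem, and it is not a character by Lemma~\ref{lem:characters}. So $\dim\sigma^{(t_0)}\ge2$ for some $t_0$. Since weights have multiplicity one, this space contains two weights that differ at $t_0$ and nowhere else. Let $\psi$ be their quotient. By Lemma~\ref{lem:triangle}(ii) on $\Ycal_{S/A}$, there is an eigenfunction of weight $\psi$ with eigenvalue $O(\eta)$.

Hence $\psi$ occurs in an irreducible space $\bigotimes_t\theta^{(t)}$ of eigenfunctions with eigenvalue $O(\eta)$. For $t\ne t_0$ the representation $\theta^{(t)}$ has an $A$-invariant vector, so it is trivial on the normal subgroup $A$. By multiplicity one it is a character. If $\theta^{(t_0)}$ is also a character, we contradict Lemma~\ref{lem:characters}, because $\psi\ne1$. Otherwise Lemma~\ref{lem:rank} gives $\lambda(\ad\theta^{(t_0)})\ll\eta$, which contradicts Lemma~\ref{lem:fixed}. This completes the induction.

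\section{Proofs of the applications}\label{sec:applications}

\subsection{Farey neighbours}

\begin{proof}[Proof of Corollary~\ref{cor:farey}]
Let $\mathcal F$ be the set of $\mat{x'}{x}{z'}{z}\in\SL_2(\R)$ with
\[
x<0<x',\qquad 0<z,z'\le1,\qquad z+z'>1.
\]
For almost every $g$ there is exactly one $\gamma(g)\in\SL_2(\Z)$ with $g^{-1}\gamma(g)\in\mathcal F$. Indeed, among the primitive vectors $(x,z)$ of the column lattice $g^{-1}\Z^2$ with $0<z\le1$, one has to take those for which $x/z$ is closest to $0$ from either side. The function $\gamma(g)$ is locally constant almost everywhere, and it commutes with left multiplication by $\SL_2(\Z)$. So the coset $\Gamma\gamma(g)$ is uniformly distributed with respect to $\mu$. For $g=\sn(a/q)\sa(Q^{-2})$ we have $\gamma(g)=\gamma_Q(a/q)$, and the corollary follows from Theorem~\ref{thm:main}.
\end{proof}

\subsection{Hecke correspondences}

\begin{proof}[Proof of Theorem~\ref{thm:hecke}]
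A gap passes from a cover to its base. We may therefore replace $\Gamma$ by $\Gamma^\circ\cap\Gamma(N)$ and assume that $\Delta\subseteq\Gamma(Nt)$. For $t>1$ the surface in question is a component of $\Delta\backslash(\Hh\times G^{\{1,t\}})$. The functions on this space decompose into sections of the bundles $\sigma\otimes\sigma'_t$. The trivial bundle occurs once and is covered by Selberg's theorem. All the others are covered by Lemma~\ref{lem:two}. For $t=1$ we use Lemma~\ref{lem:fixed} instead.
\end{proof}

\section{Conclusion and future work}\label{sec:conclusion}

\subsection{The endpoint}
For $Q=q-1$, Corollary~\ref{cor:farey} would become a statement about the cosets of the matrices with lower left entry $q$, and so about the Kloosterman sums of $\Gamma$. This is not proved here. It is related to the conjecture of Mazur and Rubin on the residues of modular symbols, which is known on average over the denominator \cite{LS}. A conjecture of this kind for prime power denominators is studied in \cite{Cusp}, and central limit theorems for a fixed denominator are obtained in \cite{CLT}. At the endpoint the parameter $H$ of Theorem~\ref{thm:walk} is at most $1$, and the random walk does not move.

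\subsection{The auxiliary prime}
The condition $\ell_1\nmid q$ enters only through Lemma~\ref{lem:characters}, whose constant depends on $\ell_1$. To remove it, it would be enough to prove Lemma~\ref{lem:uniform} uniformly for the characters $\chi/\chi^{h_1}$ as $\ell_1$ varies.

\subsection{Rates and other lattices}
Theorem~\ref{thm:main} is qualitative. The amplifier has only $q^{o(1)}$ terms, so the argument cannot give a power saving. The constant in Lemma~\ref{lem:uniform} is obtained by contradiction and is not effective. Finally, the proof uses the commensurator of $\Gamma$ throughout, and it says nothing about nonarithmetic lattices.

\end{document}
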